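\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\M{{\mathcal M}}
\def\bg{{\mathbf g}}
\def\bW{{\mathbf W}}
\def\bB{{\mathbf B}}
\def\bR{{\mathbf R}}
\def\FF{{\mathbb F}}
\def\KK{{\mathbb K}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cR{{\mathcal R}}
\def\p{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\ep{\epsilon}

\begin{document}
\title[]{Huygens' principle in four dimensions and the method of descent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth Lorentzian spacetime $(\M^{3+1},\bg)$ on which an operator $\Box_\bg+q$ obeys Huygens' principle is, on a dense open set, locally conformal to Minkowski space or to a plane wave. This solves Hadamard's problem for self-adjoint scalar equations in four dimensions, with the answer conjectured by Carminati and McLenaghan.
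\end{abstract}
\maketitle

\section{\bf Introduction}

We study the scalar wave equation on a smooth Lorentzian spacetime $(\M,\bg)$. In the Minkowski space ${\mathbb R}^{3+1}$, Kirchhoff's formula shows that signals travel exactly on the light cone. This is Huygens' principle. In ${\mathbb R}^{2+1}$ the method of descent produces an integral over the solid cone, and a sharp signal leaves a tail.

Both formulae have geometric versions on curved backgrounds, due to Klainerman and Rodnianski \cite{KR} in dimension $3+1$ and to Wang \cite{Wang} in dimension $2+1$. The first is still an integral over the cone, but the unknown appears in its error terms, and the exact fundamental solution in general has a tail. Hadamard \cite{Had} asked in 1923 for all equations without one. In this paper we answer his question for the operators $\Box_\bg+q$ in dimension $3+1$.

G\"unther \cite{Gu65} discovered that plane waves obey Huygens' principle, and McLenaghan \cite{Mc69} showed that there are no further examples among vacuum spacetimes. Carminati and McLenaghan \cite{CM} conjectured that, up to conformal changes, there are no further examples at all. The conjecture has been studied one Petrov type at a time, by expanding the tail at the vertex of the cone and solving the first few of the resulting tensor equations. This settled type N \cite{CM}, type D (see the survey \cite{BSW}) and, with computer algebra, type III \cite{CMS}. A partial result for type II is given in \cite{CCMW}. Type II and the general type I remained open.

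We do not expand at the vertex. Our starting point is that the tail becomes infinite at a generic caustic, so that caustics of tail-free waves must be very special. For waves in flat space this goes back to Friedlander \cite{Fr47}. Huygens' principle is a local property, and a small light cone has no caustics. We observe, however, that the principle is an algebraic relation between data at two points of a null geodesic. It therefore persists on the Zariski closure of the geodesic flow, which is a version of Malgrange's Galois groupoid \cite{Mal,CW}. This closure does contain conjugate points, unless the Weyl tensor vanishes.

At such a conjugate point the light cone must focus on a curve. Near the curve the wave is cylindrical, and the problem descends to ${\mathbb R}^{2+1}$, where only the angular modes $e^{\pm i\vartheta/2}$ give a simple wave without tail. This singles out a null direction. We prove that all conjugate points single out the same direction, and that it forces the Weyl tensor to be of type III or N. The published theorems on these two types finish the proof. Self-adjointness is essential in the descent step, and we make no claim about operators with first order terms.

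The plan is as follows. Section \ref{setup} states the main theorem. Section \ref{closure} constructs the closure of the flow and carries Huygens' principle over to it. Section \ref{descent} contains the descent argument and Section \ref{direction} the uniqueness of the null direction. The proof is completed in Section \ref{final}. In the Appendix we establish the existence of conjugate points.

\section{\bf Spacetimes without tails}

Let $(\M,\bg)$ be a smooth Lorentzian manifold of dimension four,\footnote{The signature is $(-,+,+,+)$. We write $\la\cdot,\cdot\ra$ for the metric and use it to identify vectors with covectors.} with scalar curvature $\bR$, Weyl tensor $\bW$ and Bach tensor $\bB$. Let $P=\Box_\bg+q$, where $q$ is a smooth real function. We say that $P$ obeys Huygens' principle if its local retarded and advanced fundamental solutions are supported on light cones.

\subsection{\bf Set-up and main result}\label{setup}

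Let $\Gamma(x,y)$ be the squared geodesic distance and let $U_0(x,y)^{-2}$ be the Jacobian of $\exp_y$ at $\exp_y^{-1}x$. With $P$ acting in $x$, one has $P(U_0/\Gamma)=(PU_0)/\Gamma$. A plane wave is a metric of the form
\begin{equation}\label{pw}
2\,du\,dr+h_{ij}(u)\,dx^idx^j,\qquad i,j=1,2.
\end{equation}
This includes Minkowski space. We rely on the following known results.

\begin{itemize}
\item[(K1)] $P$ obeys Huygens' principle if and only if $PU_0=0$ on $\{\Gamma=0\}$. This condition implies $q=-\bR/6$ and $\bB=0$, and for this $q$ it is conformally invariant \cite{Gu88}.
\item[(K2)] The operator $\Box_\bg-\bR/6$ obeys Huygens' principle on no spacetime of Petrov type III \cite{CMS}.
\item[(K3)] A spacetime of type N on which it does is locally conformal to a plane wave \cite{CM}.
\end{itemize}

\begin{theorem}[Main theorem]\label{main}
Suppose that $\Box_\bg+q$ obeys Huygens' principle on $(\M,\bg)$. Then $q=-\bR/6$, the Weyl tensor is at every point zero or of type N, and on a dense open subset of $\M$ the metric is locally conformal to a plane wave \eqref{pw}.
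\end{theorem}

Every plane wave occurs. Indeed, for \eqref{pw} we have $\bR=0$, and $U_0(\cdot,y)$ is a function of $u$ alone, so that $\Box_\bg U_0=0$.

We will work with Taylor series. Let $\FF$ be a real closed field.

\begin{definition}
A Huygens germ over $\FF$ is a Lorentzian metric with coefficients in $\FF[[x^0,\dots,x^3]]$ such that $\bB=0$ and $\Gamma$ divides $PU_0$, where $P=\Box_\bg-\bR/6$.
\end{definition}

These conditions are polynomial equations in the Taylor coefficients of $\bg$ and in $1/\det\bg(0)$. They are invariant under formal coordinate changes and conformal changes.

\begin{theorem}\label{formal}
The Weyl tensor of a Huygens germ is nilpotent as an operator on two-forms.
\end{theorem}

Nilpotency means that $\bW$ is zero or of type III or N. From now on we fix a Huygens germ with $\bW\not\equiv0$. All manifolds and maps below are formal, and a function is called regular if it is a power series.

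\subsection{\bf The closure of the null geodesic flow}\label{closure}

Let $K$ be the fraction field of $\FF[[x]]$, ordered so that the coordinates are infinitesimal. By $\Omega$ we denote an algebraically closed extension of $\FF$, which we enlarge whenever necessary.

A \emph{point} is an $\FF$-embedding $\iota:K\to\Omega$. The expansion $f\mapsto\sum\iota(\p^\alpha f)x^\alpha/\alpha!$ turns $\bg$ into a formal spacetime $M$ over $\Omega$, and carries along every tensor with coefficients in $K$. Such a tensor vanishes identically if it vanishes at one point. In the same way, any formal object can be \emph{re-centred} at the generic point of an irreducible formal subvariety, by Taylor expansion over the function field of that subvariety.

The projectivized null cone at a point is its \emph{sky}. It is a smooth quadric surface, so two \emph{lines} pass through each of its elements. Its sections by the planes $n^\perp$ with $\la n,n\ra\ne0$ are called \emph{circles}. The line spanned by $p$ and $m$ is \emph{principal} if $\bW(p,m,p,m)=0$. Because the signature is Lorentzian, the two rulings of the sky are conjugate over $K$. This has two consequences.
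\begin{itemize}
\item[(L1)] There are finitely many principal lines, and they are algebraic over $\iota(K)$.
\item[(L2)] Any two lines that are transcendental over $\iota(K)$ are related by an automorphism of $\Omega$ fixing $\iota(K)$.
\end{itemize}

A \emph{ray} is a point together with a null covector $p\neq0$. Let $\Sigma$ be its formal neighborhood in the bundle of null cones, and let $N$ be the quotient of $\Sigma$ by the geodesic vector field $D$. The form $\theta=p\cdot dx$ descends to $N$. A \emph{link} from one ray to another is an isomorphism $\chi:N_1\to N_2$ preserving $\theta$. Using coordinate hyperplanes transversal to the rays, we describe a link by $\iota_1,\iota_2,p_1,p_2$ and the Taylor coefficients of $\chi$. Another choice of hyperplanes changes these coefficients by an invertible rational substitution.

Let $\KK$ be the function field of the null cone over $K$. The geodesic flow gives an embedding $e^{sD}:\KK\to\KK[[s]]$ and a link $\chi_s$ over $\KK((s))$, from the generic ray to its image.

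\begin{definition}
A relation is a polynomial in $p_1$, $p_2$ and the Taylor coefficients, with coefficients in $K\otimes_\FF K$, which vanishes at $\chi_s$. A link is admissible if it satisfies all relations.
\end{definition}

Admissibility is preserved by automorphisms of $\Omega$ over $\FF$. An admissible link preserves every first integral of $D$ that belongs to $K[p]$. We will also use the following continuation principle. Suppose that a family of links with fixed $\iota_1,\iota_2$ depends rationally on a parameter in a smooth irreducible variety. If it is admissible on the formal neighborhood of one parameter, then it is admissible wherever it is defined.

\begin{lemma}\label{groupoid}
Admissibility is preserved by re-centring along $\Sigma_1\times_N\Sigma_2$, by inversion and by composition.
\end{lemma}

\begin{proof}
The seven coordinate derivations of $\KK$, together with $\p_s$, act on the data of $\chi_s$ as total derivatives along $\Sigma_1\times_N\Sigma_2$ and span all of them. Hence total derivatives of relations are relations, and the first claim follows from Taylor's formula.

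The identity link is admissible. It remains to show that $\chi_2\chi_1^{-1}$ is admissible when $\chi_1,\chi_2$ are admissible and have the same source. It suffices to do so after re-centring at the generic point of $\Sigma$, so we may assume that the source is an embedding of $\KK$. The map
\[
\KK[[s_1]]\otimes_\KK\KK[[s_2]]\longrightarrow\KK[[s_1,s_2]]
\]
is injective. Therefore the pair $(\chi_1,\chi_2)$ satisfies every polynomial equation over $\KK$ that is satisfied by $(\chi_{s_1},\chi_{s_2})$. Finally, $\chi_{s_2}\chi_{s_1}^{-1}$ is the flow for time $s_2-s_1$, and so it satisfies all relations.
\end{proof}

We next attach a phase to a link. Choose coordinates on $N$ with $\theta=\rho(d\sigma-\eta\cdot d\xi)$, such that $\xi=(\xi_1,\xi_2)$ vanishes at the ray and restricts to coordinates on the finitely many skies under consideration. The sky of $x$ is then a graph
\[
\sigma=\phi(x,\xi),\qquad\eta=\phi_\xi,\qquad\mbox{with } p=\rho\,d_x\phi .
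\]
We take $\rho=1$, so that $D=\nabla\phi$, and set
\[
\gamma_{ij}=\la d\phi_{\xi_i},d\phi_{\xi_j}\ra,\qquad a=(\det\gamma)^{1/4}.
\]
The form $\gamma$ is nondegenerate, and its null directions are tangent to the two lines of the sky. We have
\begin{equation}\label{transport}
D\phi=D\phi_\xi=0,\qquad D\phi_{\xi\xi}=-\gamma,\qquad 2Da+a\,\Box_\bg\phi=0.
\end{equation}
The first three identities come from $\la d\phi,d\phi\ra=0$. The last holds because $a^2*d\phi=\pm d\phi\wedge d\phi_{\xi_1}\wedge d\phi_{\xi_2}$ is closed.

For a link we use the same coordinates on $N_1$ and $N_2$ and put
\[
T=\phi_1(x,\xi)-\phi_2(y,\xi),\qquad\cC=\{T=T_\xi=0\},\qquad\Delta=\det T_{\xi\xi}.
\]
The smooth manifold $\cC$ consists of the pairs $(x,y)\in M_1\times M_2$ together with a common geodesic, and $\Delta=0$ means that $x$ and $y$ are conjugate. We call $T_0=T(0,0,\cdot)$ the \emph{phase} of the link, and the rank of $T_0''(0)$ its \emph{rank}. Where $\Delta\neq0$, formal stationary phase gives
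\begin{equation}\label{sp}
\frac{\lambda}{2\pi}\int e^{-\lambda T}a_1a_2\,d\xi\sim e^{-\lambda\Phi}\,U\left(1+\lambda^{-1}\cE+\cdots\right),\qquad U=a_1a_2\Delta^{-1/2}.
\end{equation}
Here $\Delta^3\cE$ is a polynomial in the $\xi$-derivatives of $T$ and $\log(a_1a_2)$. If $T_{\xi\xi}$ has rank one and kernel $v$, this polynomial is a nonzero multiple of $T_{\xi\xi\xi}(v,v,v)^2$.

For fixed $y$, the null hypersurface $\{\Phi=0\}\subset M_1$ is ruled by the geodesics in the sky of $y$. Let $dA$ be the area element of its cross sections, and let $d\omega=a_2^2\,d\xi$ be that of the surface $\xi\mapsto d_y\phi_2$ in the null cone at $y$. Differentiating $T_\xi=0$ gives $dA=\pm\Delta a_1^{-2}d\xi$, so that
\begin{equation}\label{area}
U^2=\pm\, d\omega/dA.
\end{equation}
If $\Phi$ is rescaled, and the covectors with it, then the square root of the right side changes by the same factor. Thus \eqref{area} describes the pole of $U/\Phi$ independently of the coordinates.

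\begin{proposition}\label{huy}
For an admissible link there holds
\begin{equation}\label{H}
\Delta^4\left(2D_1\cE+a_1^{-1}Pa_1\right)=0\quad\mbox{on }\cC.
\end{equation}
Where $\Delta\ne0$, this says that $P(U/\Phi)$ is regular.
\end{proposition}

\begin{proof}
By \eqref{transport}, $P(e^{-\lambda T}a_1)=e^{-\lambda T}Pa_1$. Applying $P$ to \eqref{sp} and comparing three orders in $\lambda$, we find
\[
P(U/\Phi)=(PU)/\Phi,\qquad U^{-1}PU=2D_1\cE+a_1^{-1}Pa_1.
\]
This proves the second assertion.

For the link $\chi_s$, the hypersurface $\{\Phi=0\}$ is the light cone of $y$. On it we have $U_0^2=\pm s^2d\omega/dA$ and $d_x\Gamma=\pm2s\,d_x\Phi$, where $s$ is the affine distance. Hence $U/\Phi$ is a constant multiple of $U_0/\Gamma$ plus a regular function, and \eqref{H} holds for $\chi_s$ in any coordinates. The Taylor coefficients of the left side of \eqref{H} are regular algebraic functions of the link and of the coordinates on $N$. Coordinates at any ray are specializations of coordinates at the generic ray. Therefore \eqref{H} passes to all admissible links.
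\end{proof}

\begin{lemma}\label{principal}
Consider a Lagrangian plane of Jacobi fields, with values in $p^\perp/p$, along the geodesic of a ray. If these fields are everywhere linearly dependent, then the ray lies on a principal line.
\end{lemma}

\begin{proof}
A basis of the plane has the form $f_1e,f_2e$, with $e(0)\ne0$ and $f_1,f_2$ linearly independent. The Lagrangian condition reads $(f_1\dot f_2-\dot f_1f_2)\la e,e\ra=0$, so $e$ is null. A null direction in the two-dimensional bundle $p^\perp/p$ is parallel. The Jacobi equation now gives $\bW(p,e,p,e)=0$.
\end{proof}

The next lemma excludes ordinary caustics.

\begin{lemma}\label{caustic}
Let $T_0$ be the phase of an admissible link.
\begin{enumerate}
\item[(a)] Suppose that the rank is one, with kernel $v$. If $\gamma_1(v,v)\ne0$, or if the source lies on no principal line, then $T_0=f^2$ with $df\neq0$.
\item[(b)] Suppose that the rank is zero and that the cubic part of $T_0$ has a simple linear factor. Then $T_0=f^2l$ with $df\wedge dl\ne0$, and at the origin $df$ divides both $\gamma_1$ and $\gamma_2$.
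\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{transport} and Lemma \ref{principal}, in all cases $\Delta$ does not vanish identically on the orbit of $D_1$ through the origin. So $D_1^m\Delta^3$ is a unit for some $m$. Choose a regular $b$ with $2D_1b=a_1^{-1}Pa_1$. Then $D_1(\cE+b)=0$, whence
\[
(\cE+b)\,D_1^m\Delta^3=D_1^m\big(\Delta^3(\cE+b)\big).
\]
Thus $\cE$ is regular on $\cC$.

By the classification of singularities of types $A$ and $D$ (see \cite{AGV}), either $T_0$ has the asserted form, or after a change of $\xi$
\[
T_0=\xi_1^j+\xi_1^\nu\xi_2^2,\qquad j\ge3,\quad\nu\in\{0,1\}.
\]
In the latter case $\cC$ contains an arc $y=0$, $\xi=(\ep,0)$, $x=O(\ep^{j-1})$. Put $\xi=(\ep\zeta_1,\ep^{(j-\nu)/2}\zeta_2)$. As $\ep\to0$, the expansion of $\ep^{-j}T$ at $\zeta=(1,0)$ tends to that of $\zeta_1^j-j\zeta_1+j-1+\zeta_1^\nu\zeta_2^2$, and the amplitude tends to a constant. Integration in $\zeta_2$ leaves the amplitude $\zeta_1^{-\nu/2}$. In one variable, the first correction for a phase $S$ and an amplitude $F$ is
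\[
\frac{F''}{2FS''}-\frac{F'S'''}{2F(S'')^2}-\frac{S''''}{8(S'')^2}+\frac{5(S''')^2}{24(S'')^3}.
\]
Consequently
\[
j(j-1)\,\ep^j\cE\longrightarrow\frac{\nu(\nu+2)}8+\frac{\nu(j-2)}4+\frac{(j-2)(2j-1)}{24}\neq0,
\]
which contradicts the regularity of $\cE$.

In case (b), the image of the differential of the map $T_{\xi\xi}:\cC\to{\rm Sym}^2\Omega^2$ contains $\gamma_1$, $\gamma_2$ and all quadratic forms divisible by $df$. If $df$ fails to divide some $\gamma_i$, this map is a submersion. For every $v\neq 0$ there is then an arc on which $T_{\xi\xi}$ has rank one and kernel $v$. Since $\Delta^3\cE$ vanishes on the arc, $T_0'''(v,v,v)=0$. This is impossible, because the cubic part is nonzero.
\end{proof}

\subsection{\bf Descent at a focal curve}\label{descent}

\begin{definition}
A focal link is an admissible link of rank one whose kernel $v$ satisfies $\gamma_1(v,v)\ne0$ and $\gamma_2(v,v)\ne0$. Equivalently, $\Delta=0$ and $D_1\Delta\cdot D_2\Delta\neq0$ at the origin.
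\end{definition}

\begin{proposition}\label{focal}
A focal link determines a five-dimensional manifold $\cR$, submersions $\pi_i:\cR\to M_i$, and vector fields $e_i$ spanning $\ker d\pi_i$, such that $n_1=d\pi_1(e_2)$ and $n_2=d\pi_2(e_1)$ are unit vectors. Let $k_i=e_i(n_i)$ be the derivative of $n_i$ along the fibre of $\pi_i$. Then the following hold.
\begin{enumerate}
\item[(a)] The equation $\pi_1^*p_1=\pi_2^*p_2$ defines a conformal isomorphism $n_1^\perp\to n_2^\perp$.
\item[(b)] The phase vanishes along the circle $n_1^\perp$, and the source covector satisfies $\la k_1,p_1\ra\ne0$. Every null covector $p\in n_1^\perp$ with $\la k_1,p\ra\neq0$ is the source of a focal link with the same $\cR$.
\item[(c)] The vectors $k_1$ and $k_2$ are null.
\end{enumerate}
\end{proposition}

\begin{proof}
The hypersurface $\cC_0=\{\Delta=0\}$ of $\cC$ is transversal to $D_1$ and $D_2$. It therefore defines an isomorphism $\Sigma_1\cong\Sigma_2$ preserving $\theta$. By Lemma \ref{caustic} (a) at the generic point of $\cC_0$, the vector field $v\cdot\p_\xi$ is tangent to $\cC_0$. Let $\cR$ be the space of its leaves. Since $x$ and $y$ are constant on the leaves, they define $\pi_1$ and $\pi_2$.

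A lift of $e_1$ fixes $x$ and moves $\xi$ in a direction $w$ independent of $v$. Differentiating $T=T_\xi=0$ along it gives
\[
\la n_2,n_2\ra=\gamma_2^{-1}(T_{\xi\xi}w,T_{\xi\xi}w)\ne0.
\]
The same applies to $n_1$, so both can be normalized. Along a leaf, the covector $\pi_1^*p_1=\pi_2^*p_2$ annihilates $e_1$ and $e_2$. Hence the leaf is an arc of the circle $n_i^\perp$ in each of the two skies. The linear isomorphism in (a) thus maps one null cone to the other, which proves (a).

Let $\widehat\cR$ be the bundle over $\cR$ of all corresponding pairs of nonzero null covectors. We have
\begin{equation}\label{bracket}
d\pi_1[e_1,e_2]=k_1,\qquad d\pi_2[e_1,e_2]=-k_2,\qquad\la k_1,p_1\ra=-\la k_2,p_2\ra.
\end{equation}
The map from $\widehat\cR$ to the null cone bundle of $M_i$ is a local isomorphism exactly where the circle moves transversally to itself, that is, where $\la k_i,p_i\ra\ne0$. In particular this inequality holds at the given ray. At every other pair where it holds we obtain a link, which depends rationally on the pair. It is admissible by Lemma \ref{groupoid} and the continuation principle. Its two skies share the circle, and they are not tangent because $n_2$ is not parallel to $p_2$. So it is focal, and (b) follows.

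To prove (c), fix $y=0$. The geodesics in its sky are the null normals of the curve $\pi_1(\pi_2^{-1}(0))\subset M_1$, whose tangent is $n_1$. Take Fermi coordinates along this curve, with arclength $\tau$ and polar coordinates $(t,\varrho,\vartheta)$ in the normal spaces. These geodesics rule the hypersurface $\{\varrho=t\}$. We normalize their covectors by $p_1=d(\varrho-t)$. Then
\[
dA=\varrho\,(1+O(\tau,\varrho))\,d\tau\,d\vartheta .
\]
In the null cone at $y$, the vector $\p_\vartheta p_2$ is orthogonal to $n_2$, and by (a) its length is independent of $\vartheta$. Moreover $\la\p_\tau p_2,n_2\ra=-\la p_2,k_2\ra=\la p_1,k_1\ra$. At $\tau=0$, the element $d\omega$ is therefore a constant multiple of $f^2d\tau\,d\vartheta$, where
\[
f(\vartheta)^2=\la k_1,p_1\ra=\kappa_0+\kappa_1\cos\vartheta+\kappa_2\sin\vartheta
\]
and $\kappa_0,\kappa_1,\kappa_2$ are the covariant components of $k_1\in n_1^\perp$. By \eqref{area} and Proposition \ref{huy},
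\[
P\left(\frac{f(\vartheta)(1+O(\tau,\varrho))}{\varrho^{1/2}(\varrho-t)}\right)
\]
has no pole along $\varrho=t$. The same is then true of its part of lowest degree in $(\tau,t,\varrho)$. That part is given by the flat wave operator of ${\mathbb R}^{2+1}$:
\[
\left(-\p_t^2+\p_\varrho^2+\varrho^{-1}\p_\varrho+\varrho^{-2}\p_\vartheta^2\right)\frac{f}{\varrho^{1/2}(\varrho-t)}=\frac{f''+\frac14f}{\varrho^{5/2}(\varrho-t)}.
\]
We conclude that
\[
0=4f^3\left(f''+\tfrac14f\right)=\kappa_0^2-\kappa_1^2-\kappa_2^2=-\la k_1,k_1\ra.
\]
The inverse link gives the result for $k_2$.
\end{proof}

Focal links will be produced by the following lemma. A subvariety of a product is called \emph{dominant} if it projects onto both factors.

\begin{lemma}\label{simple}
Let $y_1(t),y_2(t)$ be formal curves over an algebraically closed field $\Omega_0$, with projective Zariski closures $Y_1,Y_2$. Suppose that a divisor $\{E=0\}$ on $Y_1\times Y_2$ has a dominant component of multiplicity one. Then there are $\Omega_0$-embeddings $j_1,j_2:\Omega_0((t))\to\Omega$ such that $E$ vanishes at $(j_1y_1,j_2y_2)$, while its derivatives in the directions $j_1\dot y_1$ and $j_2\dot y_2$ do not.
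\end{lemma}

\begin{proof}
The ring ${\mathcal A}=\Omega_0((t))\otimes_{\Omega_0}\Omega_0((t))$ is faithfully flat over $\Omega_0(Y_1)\otimes\Omega_0(Y_2)$, with reduced fibres. Let ${\mathfrak p}$ be a minimal prime of ${\mathcal A}$ over the given component. Then $E$ generates ${\mathfrak p}{\mathcal A}_{\mathfrak p}$.

Let $\p_1$ be differentiation in the first factor. If $\p_1E\in{\mathfrak p}$, then ${\mathfrak p}$ is stable under $\p_1$. Take a nonzero element $1\otimes b_1+\sum_{i>1}a_i\otimes b_i$ of ${\mathfrak p}$ with the fewest terms. Its derivative has fewer terms and so is zero. Hence all $a_i$ are constants and the element is a unit, which is absurd. The same argument applies to the second factor. It remains to embed ${\mathcal A}/{\mathfrak p}$ in $\Omega$.
\end{proof}

Let $p$ be a null covector with coefficients in $K$, and let $Q(s)=\phi_{\xi\xi}$ along its geodesic. The matrix $Q(s)$ represents the Lagrangian plane of Jacobi fields vanishing at $s$. Let $Y_p\subset{\mathbb P}^4$ be the Zariski closure of the curve $[1:Q:\det Q]$. It lies in the quadric of Lagrangian planes, whose polar form is $\det(Q_1-Q_2)$.

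\begin{proposition}\label{exist}
If $Y_p$ is not a smooth conic, then there is a focal link whose source is the image of the ray $e^{sD}p$ under an embedding $K((s))\to\Omega$.
\end{proposition}

The proof is given in Section \ref{app}. A conic lies in a tangent hyperplane of the quadric, so all its elements meet a fixed Lagrangian plane. By Lemma \ref{principal}, $Y_p$ can be a conic only if $p$ lies on a principal line. In view of (L1), focal links exist.

\subsection{\bf A distinguished null direction}\label{direction}

\begin{proposition}\label{touch}
If two focal links have the same source and their circles are tangent there, then the circles coincide.
\end{proposition}

\begin{proof}
Suppose not. We label the common source by $0$ and the targets by $1,2$. By Lemma \ref{groupoid}, every link appearing below is admissible.

(i) The two links identify $\Sigma_0$ with $\Sigma_1$ and $\Sigma_2$, and define two foliations of the bundle of skies by circles. Distinct tangent circles have simple contact. Hence the foliations are tangent along a smooth hypersurface $\cB$, transversal to the common direction $v$. In particular the projections $\pi_i:\cB\to M_i$ are submersions. We re-centre at the generic point of $\cB$.

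In coordinates with $v=\p_{\xi_1}$, we have at the origins of the $M_i$
\[
\phi_i-\phi_0=m_i(\xi)\,(\xi_2-c_i\xi_1^2+O(\xi_1^3))^2,\qquad m_i(0)\ne0,\quad c_1\neq c_2.
\]
Give $\xi_1,\xi_2$ the weights $1,2$. The leading part of $\phi_1-\phi_2$ is not a square, so Lemma \ref{caustic} (a) forces $m_1(0)=m_2(0)$. Thus the link from $1$ to $2$ satisfies $T=T_\xi=T_{\xi\xi}=0$ along $\cB$. The cubic part of its phase has the simple factor $\xi_2$. By Lemma \ref{caustic} (b), after a linear change of $\xi$,
\begin{equation}\label{cubic}
T_0=f^2l=\xi_1^2\xi_2+\cdots,\qquad v=\p_{\xi_1},\qquad\gamma_i\propto\xi_1(\xi_1+\mu_i\xi_2),\quad\mu_i\ne0 .
\end{equation}

(ii) Let $w_i$ span $\ker d\pi_i$ on $\cB$. Differentiating $T=T_\xi=0$ along $w_1$ shows that $d\pi_2(w_1)=\alpha p_2$ for some $\alpha$. Differentiating $T_{\xi\xi}=0$ then gives $T_0'''(w_1,\cdot,\cdot)+\alpha\gamma_2=0$. The $\xi$-component of $w_1$ is nonzero. By \eqref{cubic}, it is proportional to $(\mu_2,2)$, and $\alpha\neq0$. Likewise the $\xi$-component of $w_2$ is proportional to $(\mu_1,2)$. Hence
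\[
\gamma_1(w_1,w_1)\propto\mu_2+2\mu_1,\qquad\gamma_2(w_2,w_2)\propto\mu_1+2\mu_2 ,
\]
with nonzero factors. These cannot both vanish, and we may assume $\gamma_1(w_1,w_1)\neq0$. The derivation $w_1$ then annihilates $\iota_1(K)$ and moves both lines through the ray $1$. So both lines are transcendental over $\iota_1(K)$. If $\mu_1=\mu_2$, the same holds at the ray $2$.

(iii) The curve $\{f=0\}$ is defined over the function field of $\cB$, and $T=T_\xi=0$ on it. Differentiating $T=0$ along $w_1$, we see that its covectors at $2$ are orthogonal to $p_2$. So the curve is a line $L_2$ of the sky of $2$. Similarly it is a line $L_1$ of the sky of $1$.

Along $\cB$, the equation $\pi_1^*p_1'=\pi_2^*p_2'$ now identifies the null planes over $L_1$ and $L_2$ linearly. Since $w_i$ is transversal to $L_i$, the resulting plane bundle over $\cB$ maps to the null cone bundle of $M_i$ by a local isomorphism at each nonzero element. By continuation we obtain an admissible link from every $p_1'$ in $L_1$, whose phase vanishes to second order along $L_1$. If $p_1'$ is not parallel to $p_1$, this link has rank one, because $d\pi_2(w_1)$ is not parallel to $p_2'$. Otherwise its phase has a nonzero cubic part, by \eqref{cubic}.

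(iv) By (L2), some automorphism of $\Omega$ over $\iota_1(K)$ maps $L_1$ to the other line through $p_1$. Applying it to the links of (iii), we obtain an admissible link from the ray $1$ to a ray $3$, with
\[
\phi_3-\phi_1=\tilde f^{\,2}\,\tilde l,\qquad\tilde f=\xi_1+\mu_1\xi_2+\cdots,
\]
where $\tilde l$ vanishes at the origin to order at most one.

Suppose that $\tilde l(0)\ne0$. Then $\phi_2-\phi_3$ has rank one with kernel $(-\mu_1,1)$, and its cubic part does not vanish on this kernel. So it is not a square. If $\mu_1\neq\mu_2$, the kernel is not null for $\gamma_2$. If $\mu_1=\mu_2$, the ray $2$ lies on no principal line, by (ii) and (L1). Either case contradicts Lemma \ref{caustic} (a).

Suppose that $\tilde l(0)=0$. Then $\phi_0-\phi_3$ has rank one with kernel $v$. By Lemma \ref{caustic} (a) its cubic part vanishes on $v$, and so $\tilde l=c\,\xi_2+\cdots$ with $c\ne0$. It follows that
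\[
\phi_3-\phi_2=\xi_2\left(c(\xi_1+\mu_1\xi_2)^2+\xi_1^2\right)+\cdots.
\]
The quadratic factor is nondegenerate. Hence this cubic has a simple factor, and its only possible double factor is $\xi_2$, which does not divide $\gamma_2$. This contradicts Lemma \ref{caustic} (b).
\end{proof}

\begin{theorem}\label{unique}
There is a null vector field $k$ with coefficients in $K$ such that $k_i$ is parallel to $k$, for $i=1,2$ and every focal link.
\end{theorem}

\begin{proof}
Fix a point $\iota$ over an algebraically closed field $\Omega_0$. For a focal link from $\iota$, let $n(t)$ be the restriction of $n_1$ to the fibre of $\pi_1$. By Proposition \ref{focal}, $n$ is a curve of unit vectors whose velocity $\dot n$ is null and nonzero. Given two such curves $n,n'$, put
\[
E=\la n,n'\ra^2-\la n,n\ra\la n',n'\ra .
\]
Let $Y$ and $Y'$ be the closures of $([n],[\dot n])$ and $([n'],[\dot n'])$ in ${\mathbb P}^3\times{\mathbb P}^3$.

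We claim that $\{E=0\}\subset Y\times Y'$ has no dominant component of multiplicity one. Otherwise Lemma \ref{simple} gives two focal links from $\iota$, with normals $n,n'$ that satisfy, after a change of sign,
\[
\la n,n'\ra=1,\qquad\la\dot n,n'\ra\neq0,\qquad\la n,\dot n'\ra\ne0 .
\]
Their circles are distinct and tangent at the null covector $p=n'-n$. By Proposition \ref{focal} (b), both links can be moved to the source $p$. This contradicts Proposition \ref{touch}.

We next show that $[\dot n]$ is constant. Suppose not. The vector $\ddot n$ is orthogonal to $n$ and $\dot n$, so $\la\ddot n,\ddot n\ra\not\equiv0$. It follows that $\dot n,\ddot n,\dddot n$ is a basis of $n^\perp$ for generic $t$, and that
\begin{equation}\label{four}
\la n(t),n(t+\delta)\ra=1+\tfrac1{24}\la\ddot n,\ddot n\ra\,\delta^4+\cdots.
\end{equation}
Each of the curves $[n]$ and $[\dot n]$ determines the other by differentiation. Take $Y'=Y$ and let $Z$ be a component of $\{E=0\}$.

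If $Z$ is not dominant, then $\la n(t),n_*\ra$ is constant for some fixed $n_*\ne0$. Differentiating three times shows that $n(t)$ is parallel to $n_*$, which is absurd. So $Z$ is dominant, and by the claim it is multiple. On $Z$ the null vector $n'-n$ is therefore orthogonal to $n,n',\dot n,\dot n'$. Hence either $[n]=[n']$ or $[\dot n]=[\dot n']$ on $Z$. Since $Z$ is a dominant divisor, the corresponding formal curve is algebraic. Thus $Y$ is a curve and $Z$ is the diagonal.

By \eqref{four}, the divisor of $E$ is now four times the diagonal. As $E$ is quadratic in $n$, the curve $[n]$ has degree at most two and is planar. But $n,\dot n,\ddot n,\dddot n$ are independent. This contradiction shows that $[\dot n]$ is constant.

After reparametrization, any two of our curves have the form $n+tk_1$ and $n'+t'k_1'$. Their scalar product is $\alpha tt'+\beta t+\beta't'+\delta$. If $k_1$ and $k_1'$ are not parallel, then $(\alpha,\beta)\ne0$ and $(\alpha,\beta')\neq0$. For at least one sign, setting the scalar product equal to $\pm1$ then defines the graph of a M\"obius map. This is a dominant component of multiplicity one, contrary to the claim.

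So $[k_1]$ depends only on $\iota$. It is fixed by all automorphisms of $\Omega$ over $\iota(K)$ and hence is defined over $K$. Any two points are related by an automorphism, so the same field $k$ serves for all of them.
\end{proof}

\subsection{\bf Proof of Theorem \ref{main}}\label{final}

We first show that $\bg$ is conformal to a degenerate Kundt metric in the sense of \cite{CHPP}.

\begin{proposition}\label{kundt}
At every point, after a conformal change, there are coordinates $(u,r,x^1,x^2)$ with $\p_r$ parallel to $k$ in which
\begin{gather}
\la p,p\ra=2p_up_r+h^{ij}p_ip_j+2A^ip_ip_r+Vp_r^2,\label{form}\\
\p_rh^{ij}=0,\qquad\p_r^2A^i=0,\qquad\p_r^3V=0.\label{degrees}
\end{gather}
At the two ends of a focal link they can be chosen so that the isomorphism $n_1^\perp\to n_2^\perp$ preserves $p_r$.
\end{proposition}

\begin{proof}
Take a focal link. We mark the quantities on $M_2$ by a prime.

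(i) By \eqref{bracket}, the span of $e_1,e_2,[e_1,e_2]$ is the preimage under $d\pi_i$ of the span of $n_i$ and $k$. The latter plane is constant along $e_i$. So this distribution is preserved by $e_1$ and $e_2$, and is integrable. Let $u,w$ be first integrals. They descend to both $M_1$ and $M_2$. On the span of $du,dw$ each metric has rank one, with kernel $k$. By Proposition \ref{focal} (a) the two kernels agree, so they depend only on $(u,w)$.

We may thus assume that $du$ is null. We rescale both metrics so that $\la dw,dw\ra=1$, which makes $n_1^\perp\to n_2^\perp$ an isometry. Complete $u,w$ to coordinates $(u,w,r,z)$ and $(u,w,r',z')$ in which the gradient of $u$ is $\p_r$ and $\p_{r'}$ respectively. Then
\begin{gather*}
\la p,p\ra=2p_up_r+(p_w+B)^2+C,\\
B=\beta p_z+b\,p_r,\qquad C=c\,p_z^2+2c_1p_zp_r+c_2p_r^2,
\end{gather*}
and likewise on $M_2$. This is of the form \eqref{form}, with $(x^1,x^2)=(w,z)$.

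The isometry preserves $p_r=\la du,p\ra$. Hence $\cR\subset M_1\times M_2$ is invariant under $\p_r+\p_{r'}$, and is given by $r'=r+S(u,w,z,z')$. Since $k_1\ne0$, we have $S_{zz'}\neq0$. Corresponding covectors with $p_r=1$ satisfy
\[
p_z=S_z,\quad p'_{z'}=-S_{z'},\quad p_u'=p_u-S_u,\quad p_w'=p_w-S_w ,
\]
with $p_u,p_w$ arbitrary. Therefore $B'=B+S_w$ and $C'=C+2S_u$ on $\cR$, and so
\begin{equation}\label{common}
\p_rB=\p_{r'}B',\qquad\p_rC=\p_{r'}C'.
\end{equation}

(ii) Let ${\mathcal V}$ be the space of power series in $(r,z,z')$ that are polynomials of degree at most two both in $S_z$, with coefficients depending on $(r,z)$, and in $S_{z'}$, with coefficients depending on $(r',z')$. The ground field is either the fraction field of $\Omega[[u,w]]$ or, on $u=w=0$, the field $\Omega$. We claim that $\dim{\mathcal V}<\infty$.

After shifting $r$ and $r'$ we have $S=\sigma zz'+\cdots$ with $\sigma\neq0$. Give $z,z',r$ the weights $1,1,2$. The leading part $F$ of an element of ${\mathcal V}$ satisfies
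\[
X^3F=Z^3F=0,\qquad X=\p_{z'},\quad Z=\p_z-\sigma z'\p_r,\quad[X,Z]=-\sigma\p_r.
\]
Equations $X^iF=Z^jF=0$ bound the degree of $F$ in $r$, by induction on $i$. For $i=1$, apply $X^j$ to $Z^jF=0$ to get $\p_r^jF=0$. For $i>1$, the function $XF$ is annihilated by $X^{i-1}$ and $Z^{j+1}$. So $X\p_r^mF=0$ for some $m=m(i,j)$, and the case $i=1$ applies to $\p_r^mF$. Finally, the coefficient of the highest power of $r$ in $F$ has degree at most two in each of $z$ and $z'$. This proves the claim.

The space ${\mathcal V}$ is stable under $\p_r$, and by \eqref{common} it contains $\p_rB$ and $\p_rC$. Consequently all coefficients in \eqref{form} are exponential polynomials in $r$.

(iii) The field $k$ is geodesic, being parallel to $\nabla u$. If $Y_k$ were not a conic, Proposition \ref{exist} would give a focal link whose source covector is parallel to $k$. This contradicts $\la k_1,p_1\ra\ne0$. So $Y_k$ is a conic.

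Along the $r$-axis, the Jacobi equation reads $\dot x^i=h^{ij}p_j$, $\dot p_j=0$. Thus $Y_k$ is the closure of $[1:Q:\det Q]$ with $Q^{ij}=\int_0^rh^{ij}$. Since $Q^{ww}=r$, the entries of $Q$ are algebraic functions of $r$. By (ii) they are polynomials. They parametrize the conic birationally, so they have degree at most two, and so does $rQ^{zz}-(Q^{wz})^2$. This forces $Q$ to be linear. The shear of $k$ therefore vanishes at one point, and hence identically. Since $h^{ww}=1$, we obtain $\p_rh^{ij}=0$ on both $M_1$ and $M_2$.

Now \eqref{common} gives $\p_rb=\p_{r'}b'$. A function on $\cR$ that descends to both $M_i$ is annihilated by $[e_1,e_2]$, and so is independent of $r$. Thus $A^w=b$ satisfies $\p_r^2A^w=0$. If we also know that $\p_r^2A^z=0$ at both ends, then \eqref{common} gives $\p_r^2c_2=\p_{r'}^2c_2'$, and $\p_r^3V=0$ follows in the same way.

(iv) Suppose then that $\p_r^2A^z\ne0$. Let ${\mathbb E}$ be the algebraic closure of the fraction field of $\Omega[[u,w,z]]$. The functions $A^z$ and $V$ are ${\mathbb E}$-linear combinations of monomials $r^me^{\alpha r}$ with $\alpha\in{\mathbb E}$. Order the additive group of ${\mathbb E}$, and order the monomials lexicographically by $(\alpha,m)$. Reversing the order of ${\mathbb E}$ if necessary, we may assume that either the leading monomial ${\mathfrak m}$ of $A^z$ has $\alpha>0$, or $A^z$ is a polynomial of degree $m\ge2$.

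The Bach tensor is covariant under $(u,r)\mapsto(\ep u,r/\ep)$, and under $(u,x^i)\mapsto(\ep^2u,\ep x^i)$ combined with $\bg\mapsto\ep^{-2}\bg$. This leaves only the following types of terms, in which the derivatives may be distributed among the factors:
\begin{align*}
\bB_{rr}&:\quad\p_r^4V,\ \ \p_r^4(AA);&&\p_r^3A,\\
\bB_{ri}&:\quad\p_r^4(AV),\ \ \p_r^4(AAA);&&\p_r^3V,\ \ \p_r^3(AA),\ \ \p_r^3A,\ \ \p_r^2A.
\end{align*}
Only the terms after the semicolons carry further derivatives in $u,w,z$. Such a derivative preserves the exponent $\alpha$, and does not raise the degree if $\alpha=0$. So $\bB_{rr}=0$ shows that $V$ contains no monomial above ${\mathfrak m}^2$, and the terms after the semicolons are of lower order in both equations.

The leading terms therefore solve, to leading order, the corresponding Bach equations of
\[
2\,du\,dr+(dz-A(r)du)^2-V(r)du^2+dw^2.
\]
This is the product of a line with a three-dimensional Kaluza--Klein metric. The scalar $|\bW|^2$ is twice the square of the traceless Ricci tensor of the latter. With dots denoting $\p_r$, this gives
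\[
|\bW|^2=\tfrac43\psi^2-V\ddot A^2,\qquad\psi=\dot A^2-\tfrac12\ddot V.
\]
The Bach tensor is the Euler--Lagrange expression of $|\bW|^2$. Varying $V$ and $A$, we find that $\bB_{rr}=\bB_{rz}=0$ become
\[
\ddot\psi+\tfrac34\ddot A^2=0,\qquad\p_r^2(V\ddot A)+\tfrac83\,\p_r(\psi\dot A)=0.
\]
We normalize the leading terms to $A={\mathfrak m}$ and $V=V_0{\mathfrak m}^2$. If $\alpha>0$, the first equation gives $V_0=19/32$, and the second then reads $41/32=0$. If $\alpha=0$, the first gives
\[
V_0=\frac{m(19m-27)}{8(2m-1)(2m-3)},
\]
and the second reduces to $41m^2-111m+54=0$, which has no integer root. Both cases are impossible.
\end{proof}

A null geodesic congruence without twist and shear always admits, over its field of definition, a conformal factor and coordinates in which \eqref{form} holds with $\p_rh^{ij}=0$. Two such choices differ by a conformal factor independent of $r$ and a change
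\[
u\mapsto\tilde u(u),\qquad x^i\mapsto\tilde x^i(u,x),\qquad r\mapsto\alpha(u,x)\,r+\beta(u,x).
\]
These changes preserve \eqref{degrees}. Thus \eqref{degrees} holds for every such choice along $k$.

\begin{proof}[Proof of Theorem \ref{formal}]
Take the point given by the inclusion of $K$ in its real closure $\FF'$, and use real coordinates as in Proposition \ref{kundt}. Pull the metric back by the boost $(u,r)\mapsto(\ep u,r/\ep)$. By \eqref{degrees}, the resulting Taylor coefficients are polynomials in $\ep$. Setting $\ep=0$, we obtain a Huygens germ $\bg_0$ over $\FF'$, of the form \eqref{form} with
\begin{equation}\label{limit}
h^{ij}=h^{ij}(x),\qquad A^i=rA_1^i(x),\qquad V=r^2V_2(x).
\end{equation}
The existence of this limit shows that $\p_r$ is a repeated principal null direction of any metric satisfying \eqref{form} and \eqref{degrees}. The Weyl operators of the original and the limit metric have the same characteristic polynomial at the origin. It therefore suffices to show that the Weyl tensor of $\bg_0$ vanishes there.

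Suppose it does not. Then all the preceding results apply to $\bg_0$. Let $k_*$ be its distinguished null direction. We claim that we may assume $k_*$ parallel to $\p_r$. Otherwise $\p_r$ and $k_*$ are two distinct repeated principal directions. At the origin the Weyl tensor is nonzero and boost invariant, so its repeated directions are $\p_r$ and $\p_u$. It follows that the direction $k_*$ is regular, boost invariant, and transversal to $\{u=0\}$.

Choose coordinates along $k_*$ so that $u_*=r$ on the $r$-axis, and so that on $\{u=0\}$ we have $r_*=0$, $x_*=x$ and conformal factor one. In them the boost acts by $(u_*,r_*)\mapsto(u_*/\ep,\ep r_*)$. Boost invariance and \eqref{degrees} then give the form \eqref{limit} again. This proves the claim.

By \eqref{limit}, the functions $p_u$ and $rp_r-up_u$ are first integrals. Take a focal link of $\bg_0$, and mark the coordinates and momenta at its target by a prime. For all corresponding covectors in $n_1^\perp$ and $n_2^\perp$ we have
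\[
p_u=p_u',\qquad rp_r-up_u=r'p_r'-u'p_u',\qquad\sigma p_r=\sigma'p_r'.
\]
The last identity comes from Proposition \ref{kundt}, and $\sigma,\sigma'$ are units on $M_1,M_2$ that are independent of $r,r'$. The choice $p=du$ gives $u=u'$ on $\cR$. Hence $r/\sigma=r'/\sigma'$. This function descends to both $M_1$ and $M_2$, so it is independent of $r$. That is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (K1), $q=-\bR/6$, and the Taylor series of $\bg$ at any point of $\M$ is a Huygens germ over ${\mathbb R}$. By Theorem \ref{formal}, the Weyl tensor is everywhere zero or of type III or N. The set where it has type III is then open, so it is empty by (K2). On the open set $\{\bW\ne0\}$ we apply (K3). In the interior of its complement the metric is locally conformally flat. The union of these two open sets is dense.
\end{proof}

\section{\bf Appendix. Proof of Proposition \ref{exist}}\label{app}

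Write $Y=Y_p$ and $\Delta=\det(Q_1-Q_2)$. It suffices to show that $\{\Delta=0\}\subset Y\times Y$ has a dominant component of multiplicity one. Indeed, Lemma \ref{simple} then gives embeddings $j_1,j_2$. If $\chi$ is the link defined by the flow along $p$, then $j_2(\chi)\,j_1(\chi)^{-1}$ is admissible by Lemma \ref{groupoid}, and it is focal.

The variety $Y$ is geometrically irreducible. Over the real closure of $K((s))$, it has the smooth real point $Q(s)$, where its tangent space contains the definite matrix $\dot Q=-\gamma$. We use only these properties. By Tarski's transfer principle we may therefore assume that $Y$ is defined over ${\mathbb R}$.

If $Q_1-Q_2$ has rank one and kernel $v$, then $d\Delta$ is a nonzero multiple of $dQ_1(v,v)-dQ_2(v,v)$. A pair of smooth points at which both terms are nonzero lies on a component of the required kind.

Suppose first that $\dim Y\ge2$. Choose a real surface in $Y$ through the given point $Q_1$ whose tangent plane contains a definite matrix. On that plane the determinant is an indefinite nondegenerate form. By the Morse lemma, there are real points $Q_2\ne Q_1$ arbitrarily close to $Q_1$ with $\Delta=0$. The kernel $v$ is real and both tangent spaces contain definite matrices. So both terms are nonzero.

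Now let $Y$ be a curve. It is not a line, because $\dot Q$ is definite, and by assumption it is not a conic. So its degree is at least three. Let $\widetilde Y$ be its normalization. Call a complex Lagrangian plane positive if ${\rm Im}\,Q>0$. This does not depend on the real symplectic chart. The positive points of $\widetilde Y$ form a nonempty open semialgebraic set. Let $G$ be one of its components.

At a point of $\p G$, in a real chart containing it, ${\rm Im}\,Q$ has a real kernel vector $v$. The harmonic function ${\rm Im}\,Q(v,v)$ is positive in $G$ and vanishes at this point. By the minimum principle, $\p G$ has no isolated points, and so consists of finitely many analytic arcs. At a general point of such an arc, Hopf's boundary lemma gives $dQ(v,v)\ne0$. If ${\rm Im}\,Q\neq0$ there, then $(Q,\overline Q)$ is a pair of the required kind.

It remains to consider the case where all of $\p G$ is real. Then $G$ is a component of $\widetilde Y\setminus\widetilde Y({\mathbb R})$. The quotient of this set by complex conjugation is connected, so every nonreal point is positive or the conjugate of a positive point. Such planes are transversal to all real Lagrangian planes.

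Let $Q_1$ be a general real point with definite tangent. The hyperplane section $\Delta(Q_1,\cdot)$ has at least three zeros, all real, and $Q_1$ accounts for exactly two. At any other zero the kernel $v$ is real, so $dQ_1(v,v)\ne0$. The component through this pair has multiplicity one and projects onto the second factor. It also projects onto the first, because $Q_1$ is general. This finishes the proof. \qed

\end{document}
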